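\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\diam}{diam}

\title[The critical point of a two-dimensional Bose gas]{Derivation of the critical point of a two-dimensional Bose gas from the nonlinear Gibbs measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
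We consider bosons on $\mathbb Z^2$ at an arbitrary fixed temperature, with a weak on-site repulsion that saturates at large occupation numbers. We prove that, when the weak coupling limit is taken after the thermodynamic limit, the boundary of the normal phase converges to the critical point $\mu_c\leq\infty$ of the continuum complex $\Phi^4_2$ measure. Below $\mu_c$ the one-particle density matrix decays exponentially. Above $\mu_c$ the occupation of the zero mode grows at least like the diameter of the system. The proof compares the quantum gas with classical ferromagnets, uniformly in the volume, and then changes the lattice spacing by means of a Harnack inequality for derivatives of correlation functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Close to its phase transition, a weakly interacting Bose gas is expected to behave like a classical field distributed according to a nonlinear Gibbs measure. The rigorous derivation of such measures was started by Lewin, Nam and Rougerie~\cite{LNR15}, who left open the renormalization of physical interactions and the thermodynamic limit. Both are needed for the main use that physicists make of the classical field, which is to \emph{locate the transition}. In two dimensions, Prokof'ev, Ruebenacker and Svistunov~\cite{PRS} predicted that the Berezinskii--Kosterlitz--Thouless (BKT) point of every weakly interacting gas is determined by a single number, the critical point of the classical theory. We prove this for a family of lattice gases.

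\subsubsection*{The nonlinear Gibbs measure}
On the continuum torus of side $L$, the complex $\Phi^4_2$ measure is formally proportional to
\begin{equation}\label{eq:phi4}
\exp\Big(-\int \Big(|\nabla\phi|^2-\mu:\!|\phi|^2\!:+\frac12:\!|\phi|^4\!:\Big)\Big)\,d\phi .
\end{equation}
Wick ordering refers to $(-\Delta+1)^{-1}$ on $\mathbb R^2$. The susceptibility $\chi^\Phi_L(\mu)=L^{-2}\av{|\int\phi|^2}$ increases with $\mu$, and the critical point is
$$\mu_c=\sup\Big\{\mu:\ \limsup_{L\to\infty}\chi^\Phi_L(\mu)<\infty\Big\}\in(-\infty,\infty].$$
The simulations of~\cite{PRS} correspond to $\mu_c\approx0.52$.

\subsubsection*{The quantum model and the weak coupling limit}
On $\T_n=(\mathbb Z/n\mathbb Z)^2$, with $N_x=a_x^\dagger a_x$, let
\begin{equation}\label{eq:H}
H={\rm d}\Gamma(-\Delta-\nu)+\sum_x w(N_x),
\end{equation}
where $\nu$ is the chemical potential and
$$w(k)=\frac U{\alpha^2}\big((1-\alpha)^k-1+\alpha k\big)=U\binom k2-U\alpha\binom k3+\cdots .$$
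Thus $w$ is convex, close to the Hubbard interaction for $k\ll1/\alpha$, and asymptotically linear. We fix the temperature $T=1/\beta$, let $n\to\infty$ and then $U\to0$. The parameter $\alpha$ may be fixed or may tend to zero, subject to $U^{1/40}\leq\alpha\leq1/2$.

Let $\rho(g)$ be the density of the ideal gas at chemical potential $-g$. When $\alpha\log^2U\to0$, our result says that exponential decay of the one-particle density matrix is lost at
\begin{equation}\label{eq:law}
\boxed{\nu=2U\rho(UT)+UT\big(\mu_c+o(1)\big).}
\end{equation}
Since $\rho(g)=\frac T{4\pi}|\log g|+O(1)$, this is the law of~\cite{PRS} for the critical chemical potential, including the constant under the logarithm. The statement for all $\alpha$ is Theorem~\ref{thm:main}.

\subsubsection*{Earlier work}
Renormalized nonlocal measures were derived in~\cite{LNR21,FKSS22}, and the local $\Phi^4_2$ and $\Phi^4_3$ measures in~\cite{FKSS25,NZZ}. See~\cite{CKRT,NYZ,Liang} for recent extensions. In these works the limiting field is confined to a fixed volume or trap, so it has no phase transition. Infinite volume is treated on a lattice in~\cite{FKSS23}, in the region of convergence of a cluster expansion. Seiringer and Ueltschi~\cite{SU} proved exponential decay for dilute gases down to the predicted critical temperature, at leading order. In three dimensions, condensation at a small positive temperature is the subject of the recent preprint~\cite{OAI}. We know of no earlier identification of the critical point of a quantum gas with that of a continuum field theory. Convergence in finite volume does not suffice for this, because no finite-size criterion is known that covers the whole BKT phase.

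\subsubsection*{Strategy of proof}
Near the transition, changing a parameter by $\eps$ has a large effect on correlations at long distances. We therefore never estimate errors in correlation functions. Instead, every error is compensated by a small shift of the chemical potential, in the spirit of~\cite{AG}. This is done three times.

\smallskip
\noindent$\bullet$ For a classical ferromagnet, the derivative of the susceptibility with respect to the coupling between $x$ and $y$ is positive. We observe that it is also a supersolution of a Schr\"odinger equation in $x$. The resulting Harnack inequality controls the errors in Polchinski's equation~\cite{Pol} along a bond-moving transformation of the type of~\cite{Kad}. This compares different lattice spacings in every volume.

\noindent$\bullet$ In the path representation~\cite{Gin71}, we move the interaction to imaginary time zero, at the cost of a sparse set of holes. Outside the holes the gas is exactly a classical ferromagnet. The holes are then removed, as in the dilution inequalities of~\cite{DG,Pei}. This gives a lower bound.

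\noindent$\bullet$ Integrating out the nonzero Matsubara frequencies gives a classical measure with sparse non-ferromagnetic defects. This gives an upper bound.

\subsubsection*{What is not proved}
The pure Hubbard interaction $\alpha=0$ is not covered: all three steps use the saturation. We also do not prove that $\mu_c<\infty$, which is a question about~\eqref{eq:phi4} alone. If $\mu_c$ were infinite, the theorem would say that the transition of the gas leaves every window of the size considered in~\eqref{eq:law}. Independently of this, Proposition~\ref{prop:exists} shows that for fixed $\alpha$ the gas does have a transition. The critical density, the superfluid stiffness and the three-dimensional problem are not treated.

\subsubsection*{Organization of the paper}
Section~\ref{sec:ferro} collects facts on classical lattice measures, and Section~\ref{sec:statements} contains the statements. The three comparisons are carried out in Sections~\ref{sec:mesh}--\ref{sec:upper} and combined in Section~\ref{sec:proofs}.

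\section{Lattice Gibbs measures}\label{sec:ferro}

\subsubsection*{Correlation inequalities}
A \emph{ferromagnet} is a probability measure on finitely many variables $\phi_x=r_xe^{i\theta_x}$, proportional to
$$\exp\Big(\sum_{x,y} J_{xy}\bar\phi_x\phi_y\Big)\prod_x\sigma_x(d\phi_x),$$
with $J_{xy}=J_{yx}\geq0$ and $\sigma_x$ rotation invariant. We write $G(x,y)=\av{\bar\phi_x\phi_y}$, and $\av{\cdot\,;\cdot}$ for the covariance. Let $\cC$ be the convex cone generated by the functions $\prod_xf_x(r_x)\cos(\sum_xk_x\theta_x)$, with $k_x\in\mathbb Z$ and $f_x\geq0$ nondecreasing. We use three known results.

\smallskip
\noindent\textbf{(G)} \cite{Gin70}. If $O_i\in\cC$ and $\phi'$ is an independent copy of $\phi$, then $\E\prod_i(O_i(\phi)\pm O_i(\phi'))\geq0$ for all signs. In particular $\av{O_1;O_2}\geq0$. Hence expectations of elements of $\cC$ increase with $J$. If $\sigma_x=e^{-V(|\phi_x|^2)}d\phi_x$, they decrease when $V'$ increases. Moreover, if $\av\cdot_1$ is obtained from $\av\cdot_0$ by multiplying the weight by $e^O$ with $O\in\cC$, then expanding $e^{O(\phi)+O(\phi')}$ and using Jensen's inequality gives
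\begin{equation}\label{eq:cov}
\av{O_1;O_2}_0\leq\av{e^O}_0^2\av{O_1;O_2}_1\leq e^{2\av O_1}\av{O_1;O_2}_1 .
\end{equation}

\noindent\textbf{(M)} \cite{MMP}. Fix the moduli, and replace $J$ by a hermitian matrix $J'$ with $|J'_{xy}|\leq J_{xy}$. Then $|\av{e^{i(\theta_x-\theta_y)}}_{J'}|\leq\av{\cos(\theta_x-\theta_y)}_J$.

\smallskip
\noindent\textbf{(S)} \cite{BFS}. Suppose that each $\sigma_x$ has a density which is log-concave in $|\phi_x|^2$, or is a limit of such measures (for instance a fixed modulus). Let $G^S$ be the two-point function after deleting all sites outside $S$. For $x\in S$ we have the Simon--Lieb inequality
$$G(x,y)\leq G^S(x,y)+\sum_{u\in S,\,v\notin S}G^S(x,u)J_{uv}G(v,y).$$
Also, $\av{\prod_i\bar\phi_{x_i}\phi_{y_i}}$ is at most the permanent of $(G(x_i,y_j))$.

\subsubsection*{The measures}
On a discrete torus $\T$, the \emph{model} $(A,V)$ is the measure proportional to $\exp(-\av{\phi,A\phi}-\sum_xV(|\phi_x|^2))\,d\phi$. We put
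$$F=\Big||\T|^{-1}\sum_x\phi_x\Big|^2 .$$
The symbol of $-\Delta$ is $\omega(p)=\omega_1(p_1)+\omega_1(p_2)$, with $\omega_1=2-2\cos$. Momentum integrals are normalized averages over $[-\pi,\pi]^2$. For small $g>0$ let
$$l=|\log g|,\qquad c(g)=\frac1{4\pi}\log\frac{32}g=\int\frac{dp}{\omega+g}+O(gl).$$
For $K>\max(c(g),\mu)$ define
\begin{equation}\label{eq:V}
V_{g,\mu,K}(t)=g(K-\mu)t+\frac{gK^3}\Lambda e^{-t/\Lambda},\qquad\Lambda=K-c(g),
\end{equation}
and let $V_{g,\mu,\infty}(t)=-g(2c(g)+\mu)t+gt^2/2$. For the model $(-\Delta,V_{g,\mu,K})$ on $\T_n$ we write
$$Q_n(g,\mu,K)=\av F,\qquad\chi_n(g,\mu,K)=n^2\av F=\sum_xG(0,x).$$
The case $K=\infty$ is the usual lattice approximation of~\eqref{eq:phi4}, with spacing $\sqrt g$. Its convergence in finite volume is classical (see~\cite{GRS}; the proof is the same for two components):
\begin{equation}\label{eq:lattice}
Q_n(g,\mu',\infty)\to Q_L^\Phi(\mu):=L^{-2}\chi_L^\Phi(\mu)\quad\text{as }g\to0,\ n\sqrt g\to L,\ \mu'\to\mu .
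\end{equation}
Constants $C,c>0$ never depend on the volume, on $g$, on $U$ or on $\alpha$, unless this is indicated.

\begin{lemma}[\textbf{Dichotomy}]\label{lem:dich}
If $\chi_n(g,\mu,K)<n/16$ for some $n\geq3$, then there is $\theta>0$ such that $\sum_xG(0,x)e^{\theta|x|}\leq4\chi_n(g,\mu,K)$ on all sufficiently large tori.
\end{lemma}

\begin{proof}
Let $B_k$ be the square of radius $k$, and $\varphi_k=\sum G^{B_k}(0,u)$, summed over edges $uv$ with $u\in B_k$, $v\notin B_k$. By (G), $\sum_{k<n/2}\varphi_k\leq4\chi_n$, so $\varphi_k\leq1/2$ for some $k<n/2$. Take $|x|$ to be the sup norm and $\theta=1/(4k+4)$. By (S), the weighted sum $X$ satisfies $X\leq e^{1/4}(\chi_n+X/2)$.
\end{proof}

\begin{lemma}[\textbf{A priori bound}]\label{lem:apriori}
Let $A$ have a symbol between $c\omega$ and $C\omega$, and let $n\geq cg^{-1/2}$. Let $V$ be given by the first formula in~\eqref{eq:V}, with any $\Lambda$ such that $c\leq\Lambda\leq K$ and $cl\leq K\leq\Lambda+Cl$. Assume that
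\begin{equation}\label{eq:range}
|\mu|\leq C,\qquad\text{or else}\qquad K\leq Cl\ \text{ and }\ |\mu|\leq K/2 .
\end{equation}
Then $\av{|\phi_0|^2}\leq C'l$.
\end{lemma}

\begin{proof}
Suppose that $V(t)=at+W(t)+\text{const}$ with $W\geq0$, and let $\E_a$ be the Gaussian measure of covariance $(A+a)^{-1}$. By Jensen's inequality, the entropy of our measure relative to $\E_a$ is at most $n^2\E_aW$. The entropy inequality, tested on $\frac a2\sum|\phi_x|^2$, gives
$$\av{|\phi_0|^2}\leq 2a^{-1}\E_aW+(A+a/2)^{-1}(0,0).$$
So it suffices to find $a\asymp gl$ with $\E_aW\leq Cgl^2$. Let $C_1$ be large. If $K\leq C_1l$, take $a=g(K-\mu)$; then $\E_aW=gK^3/(\Lambda+(A+a)^{-1}(0,0))\leq Cgl^2$. If $K>C_1l$, then $|V'(t)|\leq Cg(l+t)$ for all $t$, and $V'(t)\geq gl$ for $t\geq Cl$. We take $a=gl$ and $\min W=0$, so that $W\leq Cg(l^2+t^2)$.
\end{proof}

\section{Derivation of the critical point: statements}\label{sec:statements}

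Let $\rho(g)=\int(e^{\beta(\omega+g)}-1)^{-1}dp$. In an ideal gas of density $\rho$, the expectation of $w(N_x)$ is $e(\rho)=U\rho^2/(1+\alpha\rho)$. We choose $g$ solving the first equation below, and then define $K$ and $\mu$ by the other two:
\begin{equation}\label{eq:scaling}
g=\frac{UT}{(1+\alpha\rho(g))^3},\qquad K=\beta\Big(\frac1\alpha+\rho(g)\Big),\qquad\boxed{\nu=e'(\rho(g))+g\mu .}
\end{equation}
Note that $g=Te''(\rho(g))/2$, that $cU|\log U|^{-3}\leq g\leq UT$, and that $cl\leq K\leq CU^{-1/40}$.

For the Gibbs state $Z^{-1}e^{-\beta H}$, let $\gamma(x,y)=\av{a_x^\dagger a_y}$. The occupation of the zero mode is $\mathcal N_0=\sum_x\gamma(0,x)$.

\begin{theorem}[\textbf{Convergence of the critical point}]\label{thm:main}\mbox{}\\
Fix $T>0$ and a compact interval $I$ not containing $\mu_c$. The following holds for all sufficiently small $U$, all $\alpha\in[U^{1/40},1/2]$ and all $\mu\in I$.

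\smallskip
\noindent{\rm(i)} If $\mu<\mu_c$, there are $C,\theta>0$, which may depend on $U,\alpha,\mu$, such that for all large $n$
$$\boxed{\gamma(x,y)\leq Ce^{-\theta|x-y|}\qquad\text{for all }x,y\in\T_n.}$$

\noindent{\rm(ii)} If $\mu>\mu_c$, then for all $n\geq g^{-1/2}$
$$\boxed{\mathcal N_0\geq c\,n .}$$
\end{theorem}

In case (ii), the average of $\gamma(0,x)$ over the torus is at least $c/n$. If $\alpha\log^2U\to0$, then $g/(UT)\to1$ and $e'(\rho(g))=2U\rho(UT)+o(U)$, which gives~\eqref{eq:law}.

The next statement does not involve $\mu_c$. Together with (i), it shows that there is a transition.

\begin{proposition}[\textbf{Existence of the low temperature phase}]\label{prop:exists}\mbox{}\\
Fix $T>0$, $\alpha\in(0,1/2]$ and $\eps\in(0,1/4)$. For small $U$, the conclusion of {\rm(ii)} holds at $\mu=\eps K$.
\end{proposition}

\section{Changing the lattice spacing}\label{sec:mesh}

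We use two families of Laplacians $\av{\phi,A_s\phi}=\sum_{\{x,y\}}c_{xy}|\phi_x-\phi_y|^2$, $0\leq s<1$, with $c_{xy}\geq0$.
\begin{itemize}
\item[(a)] $A_s$ has the symbol $s\omega+(1-s)(1-e^{-b\omega})/b$.
\item[(b)] $A_s$ is nearest-neighbour. Vertical conductances are $a_2$. Horizontal conductances are $a_1/(1-s)$ and $a_1/(1+s)$, alternately along each row.
\end{itemize}
Here $b,a_1,a_2$ stay in a compact subset of $(0,\infty)$. In (b), the columns merge in pairs as $s\to1$. The limit has conductances $a_1/2$ and $2a_2$, and its potential is doubled. The function $F$ is unchanged by the merging.

\begin{lemma}[\textbf{Harnack inequality}]\label{lem:harnack}
Consider the model $(A_s,V)$, possibly with additional couplings $J_{xy}\geq0$. Suppose that $\frac d{dr}(rV'(r^2))\leq C_0\kappa^2$ with $\kappa$ small, and that the sides of the torus exceed $10/\kappa$. Then $P(x,y)=\av{F;\Re\bar\phi_x\phi_y}$ satisfies
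$$0<P(x,y)\leq\exp\Big(C\sqrt{|\log\kappa|}\,\big(1+\kappa|x-x'|\big)\Big)P(x',y).$$
\end{lemma}

\begin{proof}
Integration by parts in $\phi_x$, tested on $\phi_y(F-\av F)$, gives
$$(A_sP(\cdot,y))_x+\av{F;V'(r_x^2)\Re\bar\phi_x\phi_y}\geq\av{\phi_y\partial_{\phi_x}F}>0 .$$
Here the contribution of $J$ has been dropped, using (G). The function $C_0\kappa^2r-rV'(r^2)$ is nonnegative and nondecreasing. So by (G) again, $u=P(\cdot,y)$ satisfies $(A_s+C_0\kappa^2)u>0$. In particular $u>0$.

We now use Moser's logarithmic estimate. For every real function $\eta$,
$$\sum_x\eta_x^2\frac{(A_su)_x}{u_x}=\sum_{\{x,x'\}}c_{xx'}\bigg[(\eta_x-\eta_{x'})^2-\Big(\eta_x\sqrt{\frac{u_{x'}}{u_x}}-\eta_{x'}\sqrt{\frac{u_x}{u_{x'}}}\Big)^2\bigg].$$
Take $\eta=1$ on a square $B$ of side $4/\kappa$, supported in the doubled square, with slope $O(\kappa)$. In case (b) take it constant across the strong bonds. It follows that $\sum_B|\nabla\log u|^2\leq C$. Since the effective resistance between two points of $B$ is at most $C|\log\kappa|$, the oscillation of $\log u$ on $B$ is at most $C\sqrt{|\log\kappa|}$. A chain of such squares joins $x$ to $x'$.
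\end{proof}

\begin{lemma}[\textbf{Monotone interpolation}]\label{lem:flow}
Let $g$ be small, the sides of the torus at least $cg^{-1/2}$, $M\asymp g^{2/5}$ and $C_s=(A_s+M^2)^{-1}$. Define $\Lambda_s$ by keeping $\Lambda_s+C_s(x,x)$ constant, starting from $\Lambda_0\geq c$. Let $cg\leq m^2\leq Cg^{17/20}$, $0\leq z\leq Cg^{17/20}$ and
$$V_s^\pm(t)=(m^2\mp sg^{7/6})t+\frac z{\Lambda_s}e^{-t/\Lambda_s}.$$
Then $\pm\partial_s\av F\geq0$ in the model $(A_s,V_s^\pm)$.
\end{lemma}

\begin{proof}
In case (b), use cells of two sites and put $\zeta=a_2\omega_1(p_2)+M^2$, $\sigma=1-s^2$. The symbol of $C_s$ is
$$\frac1{\sigma\zeta^2+4a_1\zeta+a_1^2\omega_1(p_1)}\begin{pmatrix}2a_1+\sigma\zeta&a_1(1+s+(1-s)e^{-ip_1})\\a_1(1+s+(1-s)e^{ip_1})&2a_1+\sigma\zeta\end{pmatrix}.$$
In both cases, $C_s(x,x)$ is independent of $x$ and decreases with $s$, so $\Lambda_s\geq c$. The symbol of $\dot C=\partial_sC_s$ is analytic for $|\operatorname{Im}p|\leq cM$, and bounded there by $C/(|p|+M)$. Plancherel's formula on shifted contours, the Cauchy--Schwarz inequality and periodization give
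\begin{equation}\label{eq:Cdot}
\sum_x|\dot C(x,y)|e^{cM|x-y|}\leq CM^{-1}\sqrt l .
\end{equation}

Write the model as the Gaussian measure of covariance $C_s$, weighted by $e^{-\sum_xW(r_x^2)}$ with $W(t)=V_s^\pm(t)-M^2t$. Differentiating a Gaussian expectation inserts $\sum\dot C(x,y)\partial_{\phi_x}\partial_{\bar\phi_y}$. Terms containing a derivative of $F$ vanish, because $\partial_{\phi_x}F$ does not depend on $x$ and $\dot C1=0$. The term containing second derivatives of $W$ cancels the variation of $\Lambda_s$, because $\Lambda^{-1}e^{-|\phi|^2/\Lambda}$ solves $\partial_\Lambda f=\partial_\phi\partial_{\bar\phi}f$. What remains is
$$\partial_s\av F=\pm g^{7/6}\sum_yP(y,y)+\sum_{x,y}\dot C(x,y)\av{F;f(r_x)f(r_y)\cos(\theta_x-\theta_y)},$$
where $f(r)=rW'(r^2)$. Since $|f'|\leq2M^2$, both functions $2M^2r\pm f(r)$ are nonnegative and nondecreasing. By (G), the last covariance is at most $4M^4P(x,y)$ in absolute value. Now apply Lemma~\ref{lem:harnack} with $\kappa=g^{17/40}\ll M/\sqrt l$, and~\eqref{eq:Cdot}. The double sum is at most $M^3e^{C\sqrt l}\sum_yP(y,y)$ in absolute value, and $M^3e^{C\sqrt l}\ll g^{7/6}$.
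\end{proof}

\begin{proposition}[\textbf{Halving the spacing}]\label{prop:half}
Suppose that $gK^{20}\leq C$, $K-c(g/4)\geq c$, $|\mu|\leq K/2$ and $n\geq cg^{-1/2}$. For small $g$,
$$\boxed{Q_{2n}(g/4,\mu-g^{1/7},K)\leq Q_n(g,\mu,K)\leq Q_{2n}(g/4,\mu+g^{1/7},K).}$$
\end{proposition}

\begin{proof}
Start on $\T_{2n}$ and apply Lemma~\ref{lem:flow} with family (b) twice: to the columns with mass $M^2=g^{4/5}$, and then to the rows with mass $2M^2$. We arrive at $-\Delta$ on $\T_n$. The coefficient $z$ has been multiplied by $4$, and so has $m^2$, up to $O(g^{7/6})$. The parameter $\Lambda$ has increased by
$$c(M^2)-c(4M^2)+O(M^2l)=c(g/4)-c(g)+O(M^2l).$$
The error in $\Lambda$ changes $V'$ uniformly by $O(zM^2l)\ll g^{7/6}$. We conclude by (G).
\end{proof}

\begin{proposition}[\textbf{Comparison with the continuum}]\label{prop:cont}
Suppose that $1/4\leq gK^{20}\leq1$, $|\mu|\leq C$, and that $g$ is small. There are numbers $1/2\leq a_0\leq1\leq a_-<a_+\leq2$, depending only on $g$, such that for $L=n\sqrt g\geq1$ and all $a\in[a_-,a_+]$,
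$$Q^\Phi_{aL}(\mu-g^{1/50})\leq Q_n(g,\mu,K)\leq Q^\Phi_{a_0L}(\mu+g^{1/50})+n\,e^{-g^{-1/70}}.$$
\end{proposition}

\begin{proof}
We first increase $K$ at a fixed spacing. For $K\asymp g^{-1/20}$, or larger,
$$V'_{g,\mu,K}(t)=-g\big(2c(g)+\mu+O(l^2/K)\big)+g\big(1+O(l/K)\big)\Lambda(1-e^{-t/\Lambda}).$$
The function $\Lambda(1-e^{-t/\Lambda})$ increases with $\Lambda$ and lies between $t-t^2/(2\Lambda)$ and $t$. Let $K\asymp g^{-1/20}$, $\delta\asymp g^{1/30}$ and $K+1\leq K'\leq\infty$. Then
$$V'_{(1-\delta)g,\,\mu+g^{1/40},\,K'}\leq V'_{g,\mu,K}\leq V'_{(1+\delta)g,\,\mu-g^{1/40},\,K'} .$$
The second inequality holds everywhere, and the first on $[0,\delta K/2]$.

By Lemma~\ref{lem:apriori} and (S), $\av{|\phi_x|^{2k}}\leq k!(Cl)^k$. So the event that some $|\phi_x|^2$ exceeds $\delta K/2\asymp g^{-1/60}$ contributes at most $n\exp(-g^{-1/65})$ to $\av F$. Conditioning on its complement amounts to setting $V'=+\infty$ beyond $\delta K/2$. Hence (G) gives
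\begin{multline}\label{eq:harden}
Q_n\big((1+\delta)g,\mu-g^{1/40},K'\big)\leq Q_n(g,\mu,K)\\
\leq Q_n\big((1-\delta)g,\mu+g^{1/40},K'\big)+n\,e^{-g^{-1/65}}.
\end{multline}

Now alternate Proposition~\ref{prop:half} and~\eqref{eq:harden}. At step $j\geq0$, multiply $K$ by $4^{1/20}$ and use $\delta_j=(4^{-j}g)^{1/30}$. The product $gK^{20}$ remains of order one. The shifts of $\mu$, the $\delta_j$ and the additive errors are summable. After $j$ steps take $K'=\infty$ instead, let $j\to\infty$ and use~\eqref{eq:lattice}. The limiting side length is $L\prod_j(1\pm\delta_j)^{1/2}$. Letting $\delta_0$ range over $[g^{1/30},2g^{1/30}]$ gives the interval $[a_-,a_+]$.
\end{proof}

\section{A lower bound on the density matrix}\label{sec:lower}

Put $q=1-\alpha$ and $\lambda=U/\alpha^2\leq U^{19/20}$. Up to a constant,
$$H={\rm d}\Gamma(h)+\lambda\sum_xq^{N_x},\qquad h=-\Delta+m^2,$$
and~\eqref{eq:scaling} gives
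$$m^2=\lambda\alpha-\nu=g(K-\mu)>0,\qquad z:=\beta^2\lambda/\alpha=gK^3 .$$
Let $h_B$ be the Dirichlet restriction of $h$ to $B\subset\T_n$. The free thermal propagator is
\begin{equation}\label{eq:prop}
\cG_B(\tau)=\frac{e^{-\tau h_B}}{1-e^{-\beta h_B}}=\frac1{\beta h_B}+\Gamma_B(\tau),\qquad|\Gamma_B(\tau;x,y)|\leq Ce^{-c|x-y|},
\end{equation}
for $0<\tau\leq\beta$, extended periodically. The bound holds because $\Gamma_B(\tau)$ is a function of $h_B$ which is analytic and bounded in a fixed neighbourhood of $[0,9]$.

\begin{proposition}[\textbf{Quantum to classical, from below}]\label{prop:lower}
Assume~\eqref{eq:range}. For small $U$ and all $n\geq g^{-1/2}$,
$$\boxed{\mathcal N_0\geq c\,\chi_n(g,\mu-g^{1/7},K)-Cl .}$$
\end{proposition}

We use the Feynman--Kac representation. A \emph{bridge} is a nearest-neighbour path $[0,\beta]\to\T_n$. Its weight is $e^{-\beta(4+m^2)}$ times the Lebesgue measure of its jump times. Let $N_x(\tau)$ count the bridges at $x$ at time $\tau$. Give a family of $k$ bridges the product of their weights, multiplied by $\prod_xN_x(0)!/k!$.

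Let $\PP$ be this (unnormalized) measure on families for which as many bridges start as end at every site. For $a\neq b$, let $\PP_{ab}$ be the same measure on families with one extra end at $a$ and one extra start at $b$; at these two sites $N_x(0)$ is the larger of the two counts. Then
$$Z=\PP\Big[\prod_xw_x\Big],\qquad Z\gamma(a,b)=\PP_{ab}\Big[\prod_xw_x\Big],\qquad w_x=\exp\Big(-\lambda\int_0^\beta q^{N_x(\tau)}d\tau\Big).$$
The factorials count the ways of gluing the bridges into loops, together with one open path in the case of $\PP_{ab}$. We fix $a\neq b$ and aim to replace $w_x$ by
$$w_x^0=1-\beta\lambda q^{N_x(0)}.$$

\subsubsection*{\bf Step 1: the time variable is forgotten}
Let $\ell=\lceil l^2\rceil$, and let $B=B_\ell(x)$ be a square containing neither $a$ nor $b$. Let $\cF_B$ be generated by the occupation numbers outside $B$ and by the jumps with an endpoint outside $B$. The conditional law inside $B$ is the same under $\PP$, $\PP_{ab}$ and $\PP_{ba}$, and depends only on the jumps across the boundary. We claim that, for all boundary data and all $\tau$,
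\begin{equation}\label{eq:forget}
\big|\E\big[q^{N_x(\tau)}-q^{N_x(0)}\,\big|\,\cF_B\big]\big|\leq Ce^{-c\ell}.
\end{equation}

Condition also on the matching of the entrances $(u_i,s_i)$ with the exits $(v_i,t_i)$. Inside $B$ we then have independent paths with these endpoints, and an independent Poisson gas of loops. Put $\cG_0=\cG_B(\beta;x,x)$. Summing over the visits to $(x,\tau)$, we find that the expectation of $q^{N_x(\tau)}$ is
$$\frac{\prod_i(1-p_i(\tau))}{1+\alpha\cG_0},\qquad p_i(\tau)=\frac{\alpha\,\cG_B(\tau-s_i;u_i,x)\,\cG_B(t_i-\tau;x,v_i)}{(1+\alpha\cG_0)\,\cG_B(t_i-s_i;u_i,v_i)}\in[0,1].$$
Since $m\ell\ll1$, we have $h_B^{-1}(u,x)\geq c\ell^{-2}$ for every $u\in B$. By~\eqref{eq:prop}, $p_i(\tau)/p_i(0)=1+O(e^{-c\ell})$. Interpolate between the two values and use $\sum_ip_i\prod_{j\neq i}(1-p_j)\leq1$. This proves~\eqref{eq:forget}, however many paths there are.

Suppose now that each $y\in B\setminus\{x\}$ carries either $w_y$ or $w_y^0$. Let $r$ be the ratio of the conditional expectations of the product over $B$, with $w_x$ in the numerator and $w_x^0$ in the denominator. Every factor is $1+O(\lambda)$, and the first order terms cancel by~\eqref{eq:forget}. Therefore
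$$|r-1|\leq\delta:=C\lambda^2\ell^4 .$$

\subsubsection*{\bf Step 2: replacing all the factors}
At the sites within distance $\ell$ of $a$ or $b$, we simply replace $w_x$ by $w_x^0$. This changes all weights by a factor $1+o(1)$. We divide the other sites into at most $C\ell^2$ classes, so that the squares $B_\ell(x)$ within a class are disjoint. We treat the sites one at a time, class by class.

At each stage the weight is a sum of terms $f\prod_y w_y^\#$, with $w_y^\#\in\{w_y,w_y^0\}$. Here $f\geq0$ depends only on the occupation numbers in a set $\cD$ and on the jumps with an endpoint in $\cD$. Initially there is one term, with $f=1$ and $\cD=\emptyset$. To treat $x$ in a given term, we proceed as follows.
\begin{itemize}
\item If $B_\ell(x)$ meets $\cD$, multiply $f$ by $w_x/w_x^0$ and add $x$ to $\cD$.
\item Otherwise $f$ is $\cF_B$-measurable, and $w_x$ can be replaced by $rw_x^0$ without changing the integrals under $\PP$, $\PP_{ab}$ and $\PP_{ba}$. Split the term according to $r=(1-\delta)+(r-1+\delta)$. In the second part add $B_\ell(x)$ to $\cD$, and call $x$ a \emph{seed}.
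\end{itemize}
The final terms are indexed by their sets $\xi$ of seeds. During one class, the first rule only adds sites within distance $\ell$ of the previous set $\cD$. Hence the final factor $f_\xi$ depends only on the bridges that visit
$$\cD_\xi=\bigcup_{x\in\xi}B_{\ell_1}(x),\qquad\ell_1=C\ell^3 .$$
At each splitting, the second part receives at most a fraction $p=3\delta$ of the $\PP$-integral. So the probability law on $\xi$ proportional to $\PP[f_\xi\prod w_x^0]$ is stochastically dominated by independent seeds of density $p$.

\subsubsection*{\bf Step 3: the classical field}
We have
$$k!\,(1-\beta\lambda q^k)=\int_0^\infty t^ke^{-t}\tilde w(t)\,dt,\qquad\tilde w(t)=1-\frac{\beta\lambda}qe^{-\alpha t/q}>0 .$$
Represent the balance condition at each site by an integral over an angle. Fix the bridges that visit $\cD_\xi$, and sum over the others. The fixed bridges give a monomial $O$ in $\phi,\bar\phi$. It is integrated against the ferromagnetic weight
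\begin{equation}\label{eq:ref}
\exp\big(-(1+s)\|\phi\|^2+\av{\phi,J^{\xi,s}\phi}\big)\prod_x\tilde w(|\phi_x|^2)
\end{equation}
with $s=0$. Here $J^{\xi,s}_{xy}$ is the total weight of the bridges from $x$ to $y$ that avoid $\cD_\xi$, with an extra factor $e^{-s(1+j)}$ for a bridge with $j$ jumps. Let $G_{\xi,s}$ be the two-point function of~\eqref{eq:ref}.

For $\PP_{ab}+\PP_{ba}$ the monomial $O$ is multiplied by $2\Re\bar\phi_a\phi_b$. By (G), $\av{O\Re\bar\phi_a\phi_b}\geq\av O\,G_{\xi,0}(a,b)$. Also $\gamma(a,b)=\gamma(b,a)$, and $G_{\xi,0}$ decreases with $\xi$. We conclude that
\begin{equation}\label{eq:holes}
\gamma(a,b)\geq c\,\bar G(p,0),\qquad\bar G(p,s):=\E\,G_{\xi,s}(a,b).
\end{equation}
In $\bar G$, the seeds are independent with density $p$ on the sites at distance more than $\ell_2=\lambda^{-1/4}$ from $\{a,b\}$. Excluding the closer sites costs only a constant, since $p\ell_2^2\ll1$.

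We next identify the model without holes, for $0\leq s\leq U^{9/5}$. The symbol of $J^{\emptyset,s}$ is $\vartheta e^{-\beta'\omega}$, with $\beta'=\beta e^{-s}$ and $\vartheta=e^{-\beta m^2}+O(s)$. In terms of the field $\sqrt{\vartheta\beta'}\,\phi$, the measure~\eqref{eq:ref} is the model $(A,V)$ with
\begin{equation}\label{eq:refmodel}
A=\frac{1-e^{\beta'\Delta}}{\beta'},\qquad V'(t)=m^2-\frac z{\Lambda_0^2}e^{-t/\Lambda_0}+O(U^{9/5}),\qquad\Lambda_0=\frac{\beta q}\alpha .
\end{equation}
Since $K-\Lambda_0=\beta(1+\rho(g))\leq Cl$, Lemma~\ref{lem:apriori} and (G) give $G_{\xi,s}\leq Cl$ for all $\xi$.

\subsubsection*{\bf Step 4: removing the holes}
Fix $\xi$ and an allowed site $x\notin\xi$. In the model $(\xi,s)$, put $P(y,y')=\av{\Re\bar\phi_a\phi_b;\Re\bar\phi_y\phi_{y'}}$. Let $B'=B_{\ell_2}(x)$, $J=J^{\xi,s}$ and $D=J-J^{\xi\cup\{x\},s}$. We claim that
\begin{equation}\label{eq:onehole}
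G_{\xi,s}(a,b)-G_{\xi\cup\{x\},s}(a,b)\leq C\lambda\sum_{y\in B'}P(y,y)+C\sum_{y,y'}D_{yy'}P(y,y').
\end{equation}

First switch off the factors $\tilde w$ in $B'$. The function $\log\tilde w$ is increasing, with derivative and total variation $O(\lambda)$, and $\lambda|B'|\ll1$. By~\eqref{eq:cov}, all covariances during this operation are at most $2P$. So its cost is bounded by the first term of~\eqref{eq:onehole}.

Next insert the hole. The field in $B'$ is now Gaussian, and we integrate it out. This gives couplings on the complement of $B'$, which are sums over chains of $J$-steps through $B'$. The hole lowers them by a matrix $\hat D$. Telescoping along the chains shows that $0\leq\hat D\leq R^TDR$ entrywise, where $R\phi$ is the conditional mean of the field given its values outside $B'$, before the hole is inserted.

To bound the total mass of $\hat D$, put $A=1+s-J$. Then
$$\sum_{y,y'}\hat D_{yy'}=\min_v\av{v,(A+D)v}-\min_v\av{v,Av},$$
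where $v=1$ outside $B'$. The second minimum is attained at $u=R1$, and $0\leq u\leq1$. In the first we try $v=(1-\eta)u$, where $\eta$ is the logarithmic cutoff equal to $1$ on $B_{2\ell_1}(x)$ and to $0$ outside $B'$. Since $Au=0$ in $B'$,
$$\sum_{y,y'}\hat D_{yy'}\leq\frac12\sum_{y,y'}J_{yy'}u_yu_{y'}(\eta_y-\eta_{y'})^2+\av{v,Dv}\leq\frac C{\log(\ell_2/\ell_1)}+Ce^{-\ell_1}\leq\frac Cl .$$
Hence the expectation of $\av{\phi,\hat D\phi}$ is at most $C$. By~\eqref{eq:cov}, the cost of the hole is at most $C\sum\hat D_{yy'}P_1(y,y')$, where $P_1\leq2P$ is the covariance just before its insertion. As $RP_1R^T=P_1$, this is bounded by the second term of~\eqref{eq:onehole}. Finally, restoring $\tilde w$ in $B'$ increases the two-point function. This proves~\eqref{eq:onehole}.

A bridge with $j$ jumps visits $B_{\ell_1}(x)$ for at most $C\ell_1^2(1+j)$ sites $x$. Averaging~\eqref{eq:onehole} over $\xi$ and summing over $x$, we obtain
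$$-\partial_p\bar G\leq C\ell_1^2\,(-\partial_s\bar G).$$
Therefore $\bar G(p,0)\geq\bar G(0,s)$ for $s=C\ell_1^2p\leq U^{9/5}$.

\subsubsection*{\bf Step 5: changing the kinetic energy}
Summing~\eqref{eq:holes} over $b\neq a$ now gives $\mathcal N_0\geq cn^2\av F-Cl$, with $\av F$ computed in the model~\eqref{eq:refmodel}. Apply Lemma~\ref{lem:flow} with family (a). It leads to $-\Delta$, and to
$$\Lambda_1=\Lambda_0+\int\Big(\frac{\beta'}{1-e^{-\beta'\omega}}-\frac1\omega\Big)dp+O(M^2l)=K-c(g)+O(M^2l).$$
The accumulated errors in $V'$ are $O(g^{7/6})$, and Proposition~\ref{prop:lower} follows from (G).\qed

\smallskip
We note for later use that $\Lambda_1\geq\Lambda_0\geq\beta$, so that $K-c(g)\geq\beta/2$.

\section{An upper bound on the density matrix}\label{sec:upper}

\begin{proposition}[\textbf{Quantum to classical, from above}]\label{prop:upper}
Let $|\mu|\leq C_0$. Suppose that, for some $\theta>0$ and all large $n$, the model $(-\Delta,V_{g,\mu+g^{1/7},K})$ satisfies $\sum_xG(0,x)e^{\theta|x|}\leq C_0/g$. If $U$ is small enough, depending only on $T$ and $C_0$, then the conclusion of Theorem~\ref{thm:main}{\rm(i)} holds.
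\end{proposition}

\subsubsection*{\bf Step 1: the static field}
Let $\mathsf D(a,b)=\int_0^\beta\av{e^{\tau H}a_ae^{-\tau H}a_b^\dagger}\,d\tau$. In the path representation, the open path has an arbitrary duration for $\mathsf D$, and a duration in $\beta\mathbb N$ for $\gamma$. Extending it by a rest of length at most $\beta$ costs a constant in its free weight, and increases every $w_x$. Hence $\gamma\leq C\mathsf D$.

Expand in powers of $\lambda$. Given points $(x_i,\tau_i)_{i\leq k}$ with distinct times, let $\cG$ and $\Gamma$ be the $k\times k$ matrices obtained by evaluating~\eqref{eq:prop}, for $B=\T_n$, at $(\tau_i-\tau_j;x_i,x_j)$. The free expectation of $\prod_iq^{N_{x_i}(\tau_i)}$ is $\det(1+\alpha\cG)^{-1}$.

The Fourier coefficients of $\Gamma(\tau)$ are $\beta^{-1}(h+2\pi ij/\beta)^{-1}$, $j\neq0$. They have positive real part, and $\Gamma(\tau)$ jumps by $1$ at $\tau=0$. Therefore $\Gamma+\Gamma^T\geq-1$. Put $\Phi=(\phi_{x_i})_{i\leq k}$, $S=(\alpha^{-1}+\Gamma)^{-1}$ and
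$$\cM=\det(1+\alpha\Gamma)^{-1}\exp\big(-\beta^{-1}\av{\Phi,S\Phi}\big).$$
The expectation of $\cM$ in the Gaussian measure of covariance $h^{-1}$ is $\det(1+\alpha\cG)^{-1}$. Inserting $\bar\phi_a\phi_b$ multiplies it by
$$h^{-1}(b,a)-\beta^{-1}\sum_{i,j}h^{-1}(b,x_i)(\alpha^{-1}+\cG)^{-1}_{ij}h^{-1}(x_j,a).$$
This is also the weight of the open path, averaged over its starting time. Consequently $\mathsf D(a,b)$ is the two-point function of the weight $e^{-\av{\phi,h\phi}}\Xi(\phi)$, where
$$\Xi(\phi)=\sum_{k\geq0}\frac{(-\lambda)^k}{k!}\sum_{x_1,\dots,x_k}\int_{[0,\beta]^k}\cM\,d\tau .$$

\subsubsection*{\bf Step 2: expansion of $\log\Xi$}
We use the tree formula of~\cite{BK,AR}. Replace $\Gamma_{ij}$ by $s_{ij}\Gamma_{ij}$, with $s_{ij}=s_{ji}$ and $s_{ii}=1$. Since $\cM$ factorizes when $s$ is block diagonal, the series for $\log\Xi$ is obtained by replacing $\cM$ by a sum over trees on $\{1,\dots,k\}$. Each tree contributes an average of $\prod_{ij\in\text{tree}}\partial_{s_{ij}}\cM$ over positive semidefinite matrices $s$.

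For such $s$ the bound $\Gamma+\Gamma^T\geq-1$ persists, by Schur's product theorem. Thus $|\det(1+\alpha\Gamma)|\geq(3/4)^k$, $\|S\|\leq1$, and
$$\Re\av{\Phi,S\Phi}\geq\frac3{4\alpha}\max\big(\|S\Phi\|^2,\|S^*\Phi\|^2\big)\geq\frac{c\alpha}{k^2}\|\Phi\|^2 .$$
Moreover $\partial_{\Gamma_{ij}}\cM=\beta\,\partial_{\Phi_i}\partial_{\bar\Phi_j}\cM$. Let $d_i$ be the degrees in the tree. Apply Cauchy's estimate in the independent variables $\Phi_i,\bar\Phi_i$, with radii $\sqrt{d_i}$. As $\sum d_i<2k$, the contribution of the tree is at most
$$C^k\prod_id_i!\prod_{ij\in\text{tree}}e^{-c|x_i-x_j|}\;e_\bx(\phi),\qquad e_\bx(\phi):=\exp\Big(-\frac{c\alpha}{k^2}\sum_i|\phi_{x_i}|^2\Big).$$
By Cayley's formula, the sum of $\prod d_i!$ over all trees is at most $C^kk!$. So the series converges, uniformly in $\phi$, and
\begin{equation}\label{eq:Xi}
\log\Xi=-\sum_x\frac z\Lambda e^{-|\phi_x|^2/\Lambda}+\sum_\bx v_\bx(\phi),\qquad|v_\bx|\leq\eps_\bx e_\bx .
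\end{equation}
The last sum is over tuples $\bx=(x_1,\dots,x_k)$ with $k\geq2$. For each $k$ and each site $x$,
\begin{equation}\label{eq:eps}
\sum_{\bx\ni x,\ |\bx|=k}\eps_\bx e^{c\diam\bx}\leq(C\lambda)^k .
\end{equation}
The function $v_\bx$ depends only on the field on $\bx$ and is invariant under a global phase. It is real, because $\tau\mapsto-\tau$ transposes $\Gamma$. In the first term, $\Lambda=\beta(\alpha^{-1}+\Gamma_{11})=K-c(g)+O(\lambda l)$ for large $n$.

\subsubsection*{\bf Step 3: domination by a ferromagnet with defects}
Write $e^{v_\bx}=e^{-\eps_\bx e_\bx}(1+f_\bx)$, so that $0\leq f_\bx\leq3\eps_\bx e_\bx$. Given $\phi$, declare the tuples open independently, with probabilities $f_\bx/(1+f_\bx)$. Give an open tuple the label $j=\lceil\alpha\max_i|\phi_{x_i}|^2\rceil$. Any prescribed labelled tuples are all open with probability at most the product of the numbers
$$p_{\bx,j}=3\eps_\bx e^{-c(j-1)/k^2}.$$
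Overlapping open tuples form clusters $\cK$. Let $R_\cK^2$ be $1/\alpha$ times the largest label in $\cK$.

Condition on the labelled open tuples, and on the field on each cluster up to a phase. Each cluster is then a single spin with complex couplings to its neighbours. Compare this measure with the following ferromagnet: on each cluster the field is constant with modulus $R_\cK$, and elsewhere the potential is $V_{g,\mu+g^{1/7},K}$. Denote its two-point function by $G_*$.

At fixed moduli, (M) bounds the first two-point function, in absolute value, by the second. The second is increasing in the moduli. Now consider the two laws of the moduli outside the clusters. The density of the ferromagnetic law with respect to the conditioned one is increasing. For the angular partition functions this follows from (M). For the remaining factors it follows from $|\partial_{r_x^2}\sum\eps_\bx e_\bx|\leq C\lambda^2$ and $\lambda^2l\ll g^{8/7}$. The ferromagnetic law is log-supermodular by (G), so it satisfies the FKG inequality. We obtain
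$$\mathsf D(a,b)\leq\E\,G_*(a,b).$$

\subsubsection*{\bf Step 4: summing over the defects}
Starting from a site outside the clusters, apply (S) to the complement of all clusters. On that set the two-point function is at most $G$. Starting from $y\in\cK$, we have $G_*(y,b)=R_\cK^2$ if $b\in\cK$. Otherwise (S), applied from $b$ to the complement of $\cK$, gives
$$G_*(y,b)\leq R_\cK^2\sum_{y'\in\cK}\ \sum_{v\sim y',\,v\notin\cK}G_*^{\T_n\setminus\cK}(v,b).$$
The cluster $\cK$ is deleted on the right side, so iteration involves only distinct clusters. With $\tilde G(x,y)=\sum_{|x'-x|,|y'-y|\leq1}(G(x',y')+\delta_{x'y'})$, we get
$$G_*(a,b)\leq\sum_{i\geq0}\ \sum_{\substack{\cK_1,\dots,\cK_i\\ \text{distinct}}}\ \sum_{y_j,y_j'\in\cK_j}\tilde G(a,y_1)R_{\cK_1}^2\tilde G(y_1',y_2)\cdots R_{\cK_i}^2\tilde G(y_i',b).$$
We may assume that $\theta$ is small. By~\eqref{eq:eps},
$$\sum_{\bx\ni y}\sum_{j\geq1}j\,p_{\bx,j}(2e)^{|\bx|}e^{\theta\diam\bx}\leq C\lambda^2 .$$
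Summing the possible clusters along spanning trees therefore gives
$$\sum_{\cK\ni y}R_\cK^2\,|\cK|\,e^{\theta\diam\cK}\prod_{(\bx,j)\in\cK}p_{\bx,j}\leq\frac{C\lambda^2}\alpha .$$
Thus $\sum_be^{\theta|a-b|}\E\,G_*(a,b)$ is bounded by a geometric series of ratio $CC_0\lambda^2/(\alpha g)$. This ratio tends to zero with $U$, which proves Proposition~\ref{prop:upper}.\qed

\section{Derivation of the critical point: proofs}\label{sec:proofs}

\subsubsection*{\bf Step 1: an intermediate spacing}
Since $gK^{20}\to0$ and $K\to\infty$, we can choose $\hat g=4^kg$ with $1/4\leq\hat gK^{20}\leq1$, and then $\hat g\to0$. We apply Proposition~\ref{prop:half} $k$ times. For $n\geq\hat g^{-1/2}$ and $|\mu'|\leq K/3$,
\begin{equation}\label{eq:chain}
\chi_{2^kn}(g,\mu'-C\hat g^{1/7},K)\leq\frac{\hat g}g\,\chi_n(\hat g,\mu',K)\leq\chi_{2^kn}(g,\mu'+C\hat g^{1/7},K).
\end{equation}

\subsubsection*{\bf Step 2: proof of Theorem~\ref{thm:main}(i)}
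Fix $\max I<\mu'<\mu''<\mu_c$, and take $n=\lceil\hat g^{-2}\rceil$. The upper bound in Proposition~\ref{prop:cont} gives
$$\chi_n(\hat g,\mu',K)\leq\frac4{\hat g}\chi^\Phi_{a_0L}(\mu'')+1\leq\frac C{\hat g}<\frac n{16}.$$
By Lemma~\ref{lem:dich}, the bound $C/\hat g$ holds on all large tori. By~\eqref{eq:chain}, $\chi_{2^kn'}(g,\mu+g^{1/7},K)\leq C/g$ for all large $n'$. A second application of Lemma~\ref{lem:dich} gives the hypothesis of Proposition~\ref{prop:upper}, and (i) follows.

\subsubsection*{\bf Step 3: proof of Theorem~\ref{thm:main}(ii)}
Fix $\mu_c<\mu''<\mu'<\min I$. Suppose that $\chi_n(g,\mu-g^{1/7},K)<n/16$ for some $n\geq3$. By Lemma~\ref{lem:dich} and~\eqref{eq:chain}, $\chi_{n'}(\hat g,\mu',K)$ is then bounded in $n'$. The intervals $[a_-n'\sqrt{\hat g},\,a_+n'\sqrt{\hat g}]$ cover a half-line. So the lower bound in Proposition~\ref{prop:cont} shows that $\chi_L^\Phi(\mu'')$ is bounded as $L\to\infty$. This contradicts $\mu''>\mu_c$.

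Hence $\chi_n(g,\mu-g^{1/7},K)\geq n/16$ for all $n\geq3$. Proposition~\ref{prop:lower} gives $\mathcal N_0\geq cn-Cl$, which proves (ii).\qed

\subsubsection*{\bf Step 4: proof of Proposition~\ref{prop:exists}}
For fixed $\alpha$ we have $K\leq Cl$, so Proposition~\ref{prop:lower} applies at $\mu=\eps K$. As in Step 3, it suffices to show that $\chi_n(\hat g,\eps K/2,K)$ is unbounded. Constants may now depend on $\alpha$ and $\eps$.

Put $\kappa^2=\hat gK$ and $V=V_{\hat g,\eps K/4,K}$. Then $V'(t)\leq-\eps\kappa^2/5+2\hat gt$. Choose $\ell\asymp1/\kappa$ such that the lowest Dirichlet eigenvalue of a square of side $\ell$ is at most $\eps\kappa^2/10$. Take $n\in\ell\mathbb N$ and cut the torus into such squares. In one isolated square, integration by parts and (S) give, entrywise,
$$\Big(-\Delta-\frac{\eps\kappa^2}5+4\hat g\max_xG(x,x)\Big)G\geq\mathrm{Id}.$$
Testing on the positive ground state shows that $G(x,x)\geq\eps K/40$ at some site $x$. By (S) and the Paley--Zygmund inequality, $|\phi_x|^2\geq\eps K/80$ with probability at least $1/8$.

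Join the copies of $x$ in adjacent squares by couplings $J=C'/K$. The weight remains integrable, since $J|\log\kappa|\to0$. By Wells' inequality (see~\cite[Section~3]{DG}), the correlations of these spins dominate those of the XY model with spins of length $c\sqrt K$. Its inverse temperature is of order $C'$. For large $C'$ its susceptibility is infinite~\cite{FS}. Restoring the bonds between the squares increases the susceptibility further.

Finally we decrease $J$ to zero. Let $u,v$ be joined by a new bond, and let $y$ be in the square of $u$. Lemma~\ref{lem:harnack}, used in each variable, gives $P(u,v)\leq e^{C\sqrt{\log K}}P(y,y)$. So $\av F$ does not decrease if we simultaneously lower $V'$ by a total of $CJ\ell^{-2}e^{C\sqrt{\log K}}=o(\kappa^2)$. This raises $\mu$ by $o(K)$, and the proof is complete.\qed

\end{document}
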